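# Bounded Plurisubharmonic Functions on Coverings of a Stein Manifold

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a connected Stein manifold of dimension $n\ge1$. If a solvable complex Lie group acts transitively on $X$, then $\pi_1(X)$ is almost nilpotent, by a theorem of Huckleberry and E. Oeljeklaus [10]. The results of Barth and Otte [1] and of Winkelmann [18] on Zariski-dense subgroups express the same principle: a homogeneous manifold cannot have both many holomorphic functions and a large fundamental group. Their proofs use the structure theory of Lie groups.

We drop the Lie group and keep only one of its consequences, namely that $X$ is filled by holomorphic images of $\mathbb C^m$. This property is shared by all Oka manifolds [5]. We show that it bounds the first Betti number in terms of the dimension alone. The source of the bound is the following theorem. By the rank of an abelian group $\Gamma$ we mean $\dim_{\mathbb Q}\Gamma\otimes\mathbb Q$. All coverings are connected and unramified.

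**Theorem 1.** *For a countable abelian group $\Gamma$ and $n\ge 1$ the following are equivalent.*

*(i) The rank of $\Gamma$ is at most $2n$.*

*(ii) Some $n$-dimensional Stein manifold has a Galois covering with group $\Gamma$ on which every bounded plurisubharmonic function is constant.*

In particular, every $\mathbb Z^{2n+1}$-covering of every $n$-dimensional Stein manifold carries a non-constant bounded plurisubharmonic function. This leads to a theorem of Picard type with no algebraicity or growth assumption.

**Theorem 2.** *Let $X$ be a connected Stein manifold of dimension $n$. Let $U\subset X$ be a domain which is covered, up to a set of measure zero, by the images of countably many holomorphic maps $\mathbb C^{m_i}\to X$. Let $\Gamma$ be the image of $\pi_1(U)$ in $\pi_1(X)$.*

*(a) Every abelian subquotient of $\Gamma$ has rank at most $2n$. In particular the image of $H_1(U,\mathbb Q)$ in $H_1(X,\mathbb Q)$ has dimension at most $2n$.*

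*(b) Every finitely generated subquotient of $\Gamma$ which is linear or solvable is almost nilpotent, of Hirsch length at most $2n(3+\log_2 n)$.*

**Corollary.** *(a) A connected Stein Oka manifold of dimension $n$ has $b_1\le 2n$. This applies in particular to Stein manifolds with the density property.*

*(b) Let $H\subset\mathbb C^n$ be any closed analytic hypersurface with more than $2n$ irreducible components. Then every holomorphic map $\mathbb C^m\to\mathbb C^n\setminus H$ omits a set of positive measure, and $\mathbb C^n\setminus H$ is not Oka.*

For $n=1$ the bound in Theorem 1 belongs to the classical type problem; see Mori [13], and Lin and Zaidenberg [11] for a survey of Liouville properties of coverings. Its counterpart for random walks is Dudley's theorem [4]. For quasi-projective Oka manifolds, $b_1\le 2n$ follows from the logarithmic Bloch–Ochiai theorem [14], which depends on a compactification. Varopoulos' theorem [17] gives a similar bound for quasiregular maps, but holomorphic maps in several variables are rarely quasiregular.

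The question which homotopy types occur in Oka theory goes back to Gromov [6]; see [7] for recent work, and [8] for complements of hyperplanes and of graphs. To our knowledge, no bound for $b_1$ was known for general Stein Oka manifolds of any dimension $n\ge2$.

Some questions remain open. The constant in Theorem 1 is sharp, but for Theorem 2(a) our examples only reach $2n-2$. The bound in Theorem 2(b) is probably not optimal. We do not prove that all finitely generated subgroups of $\Gamma$ are almost nilpotent, since groups of intermediate growth may escape our argument.

The proof uses the Monge–Ampère capacity of Bedford and Taylor [3]. Section 2 shows that bounded plurisubharmonic functions separate, at resolution $\theta$, at most about $\theta^{-2n}$ parts of a set if each part has capacity comparable to that of the whole. Sections 3 and 4 produce almost $\theta^{-N}$ such parts from an action of $\mathbb Z^N$. We choose the scale by minimizing a ratio of capacity and volume, so that no control of $X$ at infinity is needed. Section 5 treats entire maps and Section 6 contains the examples.

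## 2. Capacities

We write psh for plurisubharmonic. Let $W$ be a connected Stein manifold of dimension $n$, let $D\Subset W$ be a strictly pseudoconvex domain and $E\subset D$ a compact set. Put
$$\operatorname{cap}(E,D)=\sup\Big\{\int_E(dd^cw)^n:\ w:D\to[-1,0]\text{ psh}\Big\}.$$
Let $u_{E,D}$ be the upper semicontinuous regularization of the supremum of all psh functions $w\le0$ on $D$ with $w\le-1$ on $E$. We use the following facts from [3]; see [2] for manifolds.

* The function $u_{E,D}:D\to[-1,0]$ is psh and tends to $0$ at $\partial D$. It equals $-1$ in the interior of $E$ and almost everywhere on $E$. Moreover $\int_D(dd^cu_{E,D})^n=\operatorname{cap}(E,D)$.
* (Comparison principle.) If $\alpha,\beta$ are bounded psh functions on $D$ with $\liminf(\alpha-\beta)\ge0$ at $\partial D$, then
$$\int_{\{\alpha<\beta\}}(dd^c\beta)^n\le\int_{\{\alpha<\beta\}}(dd^c\alpha)^n .$$

As $D$ runs through an exhaustion of $W$, the numbers $\operatorname{cap}(E,D)$ decrease to a limit $\operatorname{cap}(E)$. The functions $u_{E,D}$ decrease to a psh function $u_E:W\to[-1,0]$. Neither limit depends on the exhaustion, so both are compatible with automorphisms of $W$. The capacity is monotone and subadditive, and $u_E$ decreases when $E$ grows.

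The first lemma is a standard estimate.

**Lemma 1.** *Let $E,L\subset W$ be compact and $t>0$. If $u_E\le-t$ on $L$, then $\operatorname{cap}(L)\le t^{-n}\operatorname{cap}(E)$.*

*Proof.* Let $0<s<t$. The open sets $\{u_{E,D}<-s\}$ increase with $D$, so they contain $L$ for large $D$. For psh $w:D\to[-1,0]$, the comparison principle with $\alpha=u_{E,D}$ and $\beta=sw$ gives $s^n\int_L(dd^cw)^n\le\operatorname{cap}(E,D)$. Take the supremum over $w$, and let $D\to W$ and $s\to t$. ∎

**Lemma 2.** *Let $v=(v_1,\dots,v_m):W\to[-1,0]^m$ have psh components, and let $\theta>0$. Let $p_1,\dots,p_k\in[-1,0]^m$ have mutual Euclidean distances at least $4\theta$. Let $L_1,\dots,L_k$ be compact subsets of the interior of a compact set $E$, with $|v-p_l|\le\theta$ on $L_l$.*

*Then*
$$\sum_{l=1}^k\operatorname{cap}(L_l)\le\big(1+(5m)^n\theta^{-2n}\big)\operatorname{cap}(E).$$

*Proof.* We may assume that $E$ has interior points. Fix $D\supset E$ and put $u=u_{E,D}$, so that $u<0$ on $D$. Replace each $v_i$ by $\max(v_i,u)$. This changes nothing on the $L_l$, and now $v\to0$ at $\partial D$.

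Consider on $D$ the functions
$$\varphi=2\sum_i v_i,\qquad \varphi_l=\varphi+|v-p_l|^2,\qquad \Phi=\sum_i(v_i^2+4v_i).$$
Each is a sum of convex increasing functions of the $v_i$, hence psh. The difference $\Phi-\varphi_l=\sum_i2(1+p_{l,i})v_i-|p_l|^2$ is psh too. Therefore $(dd^c\varphi_l)^n\le(dd^c\Phi)^n$. Since $5mu<\Phi\le0$, the comparison principle gives
$$\int_D(dd^c\Phi)^n\le(5m)^n\operatorname{cap}(E,D).$$

Suppose that $|p_l|\ge2\theta$. Given a psh function $w:D\to[-1,0]$, put $\beta=\varphi+\theta^2(w+3)$. Then
$$\varphi_l-\beta=|v-p_l|^2-\theta^2(w+3).$$
This is positive near $\partial D$, negative on $L_l$, and positive outside the set $O_l=\{|v-p_l|<2\theta\}$. Hence
$$\theta^{2n}\int_{L_l}(dd^cw)^n\le\int_{\{\varphi_l<\beta\}}(dd^c\beta)^n\le\int_{O_l}(dd^c\Phi)^n .$$
The sets $O_l$ are disjoint. So the sum of $\operatorname{cap}(L_l,D)$ over these $l$ is at most $(5m)^n\theta^{-2n}\operatorname{cap}(E,D)$.

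At most one index has $|p_l|<2\theta$, and for it we use $L_l\subset E$. Now let $D\to W$. ∎

## 3. Liouville groups

**Definition.** Let $Y\to X$ be a covering of an $n$-dimensional Stein manifold. A group $\Gamma$ of deck transformations is a *Liouville group in dimension $n$* if there is a non-empty $\Gamma$-invariant open set $V\subset Y$ such that every bounded psh function on $Y$ is constant on $V$.

By truncation, every psh function on $Y$ which is bounded above is then constant on $V$. Subgroups of $\Gamma$ are again Liouville groups in dimension $n$. So is every quotient $\Gamma/\Gamma_0$, acting on $Y/\Gamma_0$.

In this section $\Gamma$ is a Liouville group with a finite symmetric generating set $S$ containing the identity $e$. Fix a closed coordinate ball $B\subset V$ whose translates are disjoint. Let $\lambda$ be Lebesgue measure on $B$, normalized to have mass one.

Let $\rho$ be the pull-back to $Y$ of a smooth strictly psh function on $X$. For large $j$ the set $SB$ lies in one connected component $W_j$ of $\{\rho<j\}$. The domains $W_j$ are $\Gamma$-invariant and exhaust $Y$. They are Stein, because a covering of a Stein manifold is Stein [15]. For a bounded psh function $u$ on $W_j$ we put
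$$\hat u(\gamma)=\int_Bu(\gamma y)\,d\lambda(y)\qquad(\gamma\in\Gamma).$$

**Lemma 3.** *For each $\varepsilon\in(0,\frac12]$ there is a $j$ such that, for every psh function $u:W_j\to[-1,0]$ and every $\gamma\in\Gamma$,*
$$u\le(1-\varepsilon)\,\hat u(\gamma)\ \text{ on }\gamma SB,\qquad \int_B|u(\gamma y)-\hat u(\gamma)|\,d\lambda(y)\le\varepsilon .$$

*Proof.* By invariance it suffices to treat $\gamma=e$. Suppose that there is a counterexample $u_j$ for every large $j$. Then $\hat u_j(e)\ne0$, since otherwise $u_j=0$ by the maximum principle.

The functions $v_j=u_j/|\hat u_j(e)|$ are negative and have mean $-1$ on $B$. By the compactness theorem for psh functions and Hartogs' lemma [9, §3.2], a subsequence converges in $L^1_{loc}(Y)$ to a psh function $v\le0$, and $\limsup_j\sup_{SB}v_j\le\sup_{SB}v$ along this subsequence.

Now $v$ is constant on $V$, and its mean on $B$ is $-1$. Thus both inequalities hold for the $u_j$ far out in the subsequence, a contradiction. ∎

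Given $\varepsilon$, we fix such a domain $W=W_j$ and compute capacities in $W$. For a finite set $A\subset\Gamma$ put
$$c(A)=\operatorname{cap}(AB).$$
This function is monotone, subadditive and invariant under left translation.

**Lemma 4.** *(a) There is a $\kappa>0$, depending on $W$, with $c(A)\ge\kappa\,\#A$ for all $A$.*

*(b) For all $m\ge1$ we have $c(AS^m)\le(1-\varepsilon)^{-mn}c(A)$.*

*(c) If $E\subset W$ is compact and $\hat u_E\le-\frac12$ on $A$, then $c(A)\le4^n\operatorname{cap}(E)$.*

*Proof.* For (a), use the invariant strictly psh function $w=e^{\rho-j}-1$ in the definition of the capacity.

For (b), note that $\hat u_{AB}=-1$ on $A$. Applying Lemma 3 repeatedly gives $u_{AB}\le-(1-\varepsilon)^m$ on $AS^mB$, and Lemma 1 applies.

In (c), Lemma 3 gives $u_E\le-\frac14$ on $AB$, and Lemma 1 applies again. ∎

## 4. Abelian groups

Let $\Gamma=\mathbb Z^N$, $N\ge1$, be a Liouville group in dimension $n$. Put $Q=[-1,1]^N$ and $S=Q\cap\mathbb Z^N$, and fix a number $0<a<1$.

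For each integer $M\ge1$ we take the domain $W$ and the function $c$ belonging to $\varepsilon=1/(2M)$. Their dependence on $M$ is suppressed in the notation. Since $(1-\varepsilon)^M\ge\frac12$, Lemma 4(b) gives
$$c\big(A+(MQ\cap\mathbb Z^N)\big)\le2^nc(A).\tag{1}$$

When $\Gamma$ is embedded as a lattice in $\mathbb R^N$, we write $c(\Omega)=c(\Omega\cap\Gamma)$ for bounded $\Omega\subset\mathbb R^N$. A *body* is a compact convex set with interior points which is symmetric about $0$. The closed Euclidean ball of radius $r$ about $0$ is denoted by $K_r$.

**Lemma 5.** *There are a constant $b=b(n,N)>0$ and, for each $M$, an embedding of $\Gamma$ as a lattice $\Gamma_M\subset\mathbb R^N$ with the following properties.*

*(a) $\Gamma_M$ has a fundamental parallelepiped whose diameter tends to $0$ as $M\to\infty$.*

*(b) For every body $\Omega$ and all sufficiently large $M$,*
$$c(\Omega)\ge b\,\operatorname{vol}(\Omega)^a\,c(K_1).$$

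*Proof.* We begin with the standard embedding of $\mathbb Z^N$. Let
$$\mu=\inf\{\,c(P)\operatorname{vol}(P)^{-a}:\ P\supset MQ\text{ a body}\,\}.$$
For such a body we have $\frac12P+\frac12Q\subset P$. Hence the unit cubes centred at the lattice points of $P$ cover $\frac12P$. Lemma 4(a) gives $c(P)\ge\kappa2^{-N}\operatorname{vol}(P)$, and so $\mu>0$. Choose a body $P\supset MQ$ with $c(P)\le2\mu\operatorname{vol}(P)^a$.

Let $P'\supset Q$ be any body, and put $P''=\frac12P'+MQ$. Consider a lattice point $x+y$ of $P''$, with $x\in\frac12P'$ and $y\in MQ$. Round $y$ to a nearest lattice point $\delta\in MQ$. Then $x+y-\delta$ is a lattice point in $\frac12P'+\frac12Q\subset P'$. By (1) it follows that $c(P'')\le2^nc(P')$. Since $P''\supset MQ$, we obtain
$$c(P')\ge2^{-n}\mu\operatorname{vol}(P'')^a\ge2^{-n-N-1}\Big(\frac{\operatorname{vol}P'}{\operatorname{vol}P}\Big)^{a}c(P).\tag{2}$$

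By John's ellipsoid theorem there is a linear automorphism $T$ with $K_1\subset T(P)\subset K_{\sqrt N}$. Put $\Gamma_M=T(\mathbb Z^N)$. Then $T(Q)\subset K_{\sqrt N/M}$, which proves (a). It also shows that $P'=T^{-1}(\Omega)$ contains $Q$ for large $M$. Thus (2) gives (b), with $b=2^{-n-N-1}(2\sqrt N)^{-N}$. ∎

The constant $\kappa$, which we cannot control, has now disappeared. From here on we identify $\Gamma$ with $\Gamma_M$.

**Lemma 6.** *Along a subsequence of the integers $M$ there are maps $v:W\to[-1,0]^N$ with psh components, and there is one smooth map $F:\mathbb R^N\to[-1,0]^N$, such that $dF_0$ is invertible and*
$$\max_{\gamma\in\Gamma_M\cap K_1}|\hat v(\gamma)-F(\gamma)|\to0 .$$

*Proof.* Put $E_r=(\Gamma_M\cap K_r)B$ and $u=u_{E_1}$. Choose a smooth function $\chi\ge0$ with support in $K_{1/2}$ and $\chi(0)>0$. Let $\sigma_M=\sum_{\delta\in\Gamma_M}\chi(\delta)$. Define functions on $W$ and on $\mathbb R^N$, respectively, by
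$$w=\frac1{\sigma_M}\sum_{\delta\in\Gamma_M}\chi(\delta)\,u\circ\delta,\qquad f_M(x)=\frac1{\sigma_M}\sum_{\delta\in\Gamma_M}\chi(\delta-x)\,\hat u(\delta).$$
Then $w:W\to[-1,0]$ is psh, and $\hat w=f_M$ on $\Gamma_M$. Moreover $\hat w=-1$ on $\Gamma_M\cap K_{1/2}$. For $\delta\in\Gamma_M\cap K_{1/2}$, the function $u\circ\delta$ is the extremal function of a subset of $E_2$. Hence $w\ge u_{E_2}$.

By Lemma 5(a), the number of lattice points in any ball of radius $\frac12$ is $O(\sigma_M)$. So each derivative of $f_M$ is bounded independently of $M$. A subsequence therefore converges locally uniformly to a smooth function $f$. Because the lattices become dense, $f$ takes values in $[-1,0]$ and equals $-1$ on $K_{1/2}$.

We claim that the differentials $df_x$, $x\in\mathbb R^N$, span the dual space. Otherwise $f$ is invariant under translations along some unit vector $\xi$. Then $f=-1$ on each of the bodies
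$$Z_t=K_{1/2}+[-t,t]\,\xi .$$
For fixed $t$ and large $M$ this gives $\hat u_{E_2}\le\hat w\le-\frac12$ on $\Gamma_M\cap Z_t$. By Lemma 4(c),
$$c(Z_t)\le4^nc(K_2).$$
For large $M$, the ball $K_2$ is covered by $C(N)$ lattice translates of $K_1$. Lemma 5(b) now yields $b\operatorname{vol}(Z_t)^a\le4^nC(N)$. This is false for large $t$, which proves the claim.

Choose $x_1,\dots,x_N$ such that the $df_{x_i}$ are linearly independent, and choose $\gamma_i\in\Gamma_M$ with $\gamma_i\to x_i$. Then $v_i=w\circ\gamma_i$ and $F_i(x)=f(x_i+x)$ have the required properties. ∎

**Proposition 1.** *An abelian Liouville group in dimension $n$ has rank at most $2n$.*

*Proof.* By passing to subgroups it suffices to treat $\Gamma=\mathbb Z^N$. Take $v$ and $F$ from Lemma 6. There are $0<r\le1$ and $\ell\ge1$ such that
$$\ell^{-1}|x-y|\le|F(x)-F(y)|\le\ell\,|x-y|\qquad(x,y\in K_r).$$

Fix $0<\theta<r$. Choose a maximal set of points $z_1,\dots,z_k\in K_{r/2}$ with mutual distances at least $4\ell\theta$. Comparing volumes gives
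$$k\ge\Big(\frac r{8\ell\theta}\Big)^N .$$
The points $p_l=F(z_l)$ have mutual distances at least $4\theta$. Put
$$A_l=\Gamma_M\cap\big(z_l+K_{\theta/(3\ell)}\big).$$
We now take $M$ in our subsequence, large in terms of $\theta$.

For $\gamma\in A_l$ we have $|F(\gamma)-p_l|\le\theta/3$, and hence $|\hat v(\gamma)-p_l|\le\theta/2$. By Lemma 3,
$$\int_B|v(\gamma y)-\hat v(\gamma)|\,d\lambda(y)\le\frac N{2M}.$$
Thus $|v-p_l|\le\theta$ on more than half of $\gamma B$, measured by the translate of $\lambda$. Choose a compact subset of this part which lies in the interior of $\gamma B$ and has measure at least $\frac12$. Let $L_l$ be the union of these compact sets over $\gamma\in A_l$.

Since $u_{L_l}=-1$ almost everywhere on $L_l$, we have $\hat u_{L_l}\le-\frac12$ on $A_l$. Furthermore $A_l$ contains a lattice translate of $\Gamma_M\cap K_{\theta/(6\ell)}$. Lemmas 4(c) and 5(b) give
$$\operatorname{cap}(L_l)\ge4^{-n}c(A_l)\ge4^{-n}\,b\,\operatorname{vol}\big(K_{\theta/(6\ell)}\big)^a\,c(K_1).$$

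Apply Lemma 2 with $E=(\Gamma_M\cap K_1)B$ and divide by $\operatorname{cap}(E)=c(K_1)>0$. The result is
$$\Big(\frac r{8\ell\theta}\Big)^N4^{-n}\,b\,\operatorname{vol}\big(K_{\theta/(6\ell)}\big)^a\le1+(5N)^n\theta^{-2n}.$$
This inequality does not involve $M$, and $r,\ell,b$ do not depend on $\theta$. Letting $\theta\to0$ we find $N(1-a)\le2n$. As $a\in(0,1)$ was arbitrary, $N\le2n$. ∎

This proves the implication (ii)$\Rightarrow$(i) of Theorem 1.

## 5. Entire maps

We first pass from abelian groups to linear and solvable ones.

**Proposition 2.** *Let $\Gamma$ be a finitely generated Liouville group in dimension $n$ which is linear or solvable.*

*Then $\Gamma$ is almost nilpotent, of Hirsch length at most $2n(3+\log_2n)$.*

*Proof.* Lemma 4(a) and (b) give $\kappa\,\#S^m\le(1-\varepsilon)^{-mn}c(\{e\})$. Taking $m$-th roots, and letting first $m\to\infty$ and then $\varepsilon\to0$, we see that $\Gamma$ has subexponential growth.

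A finitely generated linear group without non-abelian free subgroups is almost solvable [16]. A finitely generated solvable group of subexponential growth is almost nilpotent [12], [19]. After passing to a subgroup of finite index, we may therefore assume that $\Gamma$ is torsion-free and nilpotent. We may also assume that its class $s$ is at least $1$.

Let $C^1=\Gamma\supset C^2\supset\cdots$ be the lower central series. Its first $s$ factors are infinite. The subgroup $C^{\lfloor s/2\rfloor+1}$ is thus abelian of rank at least $s/2$, and Proposition 1 gives $s\le4n$.

The $i$-th derived subgroup lies in $C^{2^i}$. So the derived series has at most $1+\log_2s\le3+\log_2n$ non-trivial factors. Each of them has rank at most $2n$ by Proposition 1. ∎

*Proof of Theorem 2.* Let $Y$ be the universal covering of $X$. Then $\Gamma$ is the stabilizer of a connected component $V$ of the preimage of $U$. The given entire maps have countably many lifts to $Y$, and their images cover $V$ up to a null set.

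A bounded psh function $u$ on $Y$ is constant on each of these images. Hence $u$ takes only countably many values on a subset of full measure in $V$. Bounded psh functions belong to $W^{1,2}_{loc}$, and the gradient of a Sobolev function vanishes almost everywhere on each level set. Thus $du=0$ on $V$, and $u$ is constant there.

Consequently $\Gamma$ and all its subquotients are Liouville groups in dimension $n$. Propositions 1 and 2 apply. For the last assertion of (a), note that the image of $H_1(U,\mathbb Z)$ in $H_1(X,\mathbb Z)$ is an abelian quotient of $\Gamma$. ∎

*Proof of the Corollary.* By definition, a manifold is Oka if holomorphic maps into it from neighbourhoods of compact convex sets in $\mathbb C^m$ can be approximated on these sets by entire maps. Approximating a local parametrization, we see that each point lies in the interior of the image of an entire map. Theorem 2 with $U=X$ gives (a). Stein manifolds with the density property are Oka [5].

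In (b), the manifold $X=\mathbb C^n\setminus H$ is connected and Stein. Let $f_0,\dots,f_{2n}$ be reduced equations of distinct components of $H$. Integration over small loops around these components shows that the classes of the forms $df_i/f_i$ are linearly independent. So $b_1(X)>2n$, and the hypothesis of Theorem 2 fails for $U=X$. ∎

## 6. Examples

Let $A$ be an abelian variety of dimension $n$ and $H$ an ample divisor. Then $A\setminus H$ is Stein. Its preimage in $\mathbb C^n$ is a $\mathbb Z^{2n}$-covering on which bounded psh functions are constant, since they extend to $\mathbb C^n$. To obtain all abelian groups of rank at most $2n$, we transfer the idea of Dudley's recurrent random walks [4] to Riemann surfaces.

*Proof of Theorem 1, (i)$\Rightarrow$(ii).* Let $\Delta=\mathbb Q^2\oplus\bigoplus_{\mathbb N}\mathbb Q/\mathbb Z$. By way of its divisible hull, $\Gamma$ embeds in $\Delta^n$. It suffices to find a parabolic Riemann surface $R$ which is a $\Delta$-covering of an open Riemann surface. Indeed, bounded psh functions on $R^n$ are then constant, and $R^n/\Gamma$ is Stein as a covering of $(R/\Delta)^n$.

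Enumerate $\Delta=\{g_1,g_2,\dots\}$. The group generated by $g_1,\dots,g_k$ has rank at most two and is therefore recurrent. Hence there is a finitely supported function $f_k$ on $\Delta$ with $f_k(0)=1$ and
$$\sum_{l\le k}\|f_k(\cdot+g_l)-f_k\|_2^2\le\frac1k .$$
Choose $0<\eta_l\le1$ so small that $\sum_{l>k}\eta_l\|f_k\|_2^2\le1/k$ for every $k$. Put $r_l=e^{-\pi/\eta_l}$.

From each sheet of $\mathbb C\times\Delta$ remove the open discs of radius $r_l$ about the points $\pm3l$, $l\ge1$. Glue the circle about $3l$ in sheet $\gamma$ to the circle about $-3l$ in sheet $\gamma+g_l$ by $(z-3l)(z'+3l)=r_l^2$. The resulting surface $R$ is a connected $\Delta$-covering of a plane with infinitely many handles.

Extend $f_k$ to $R$ as follows. On sheet $\gamma$, outside the unit discs about the points $\pm3l$, it is the constant $f_k(\gamma)$. On the connecting cylinders it is harmonic. The Dirichlet integral of this extension is
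$$\sum_l\eta_l\|f_k(\cdot+g_l)-f_k\|_2^2\le\frac5k .$$

Because $\sum1/l$ diverges, there are compactly supported radial functions $\zeta:\mathbb C\to[0,1]$ with arbitrarily small Dirichlet integral which equal $1$ on $|z|\le1$ and are constant on each annulus $3l-1\le|z|\le3l+1$. They define functions on $R$. The products $\zeta f_k$ have compact support, equal $1$ on the unit disc of sheet $0$, and can be given arbitrarily small Dirichlet integral. Thus $R$ is parabolic. ∎

Our last example shows that the bound in Theorem 2(a) cannot be lowered by more than two.

**Proposition 3.** *For every $n\ge3$ there is an $n$-dimensional Stein manifold $X$ with $\pi_1(X)=\mathbb Z^{2n-2}$ which satisfies the hypothesis of Theorem 2 with $U=X$. For $n=3$ it is an Oka manifold.*

*Proof.* Let $A$ be a product of $k=n-1$ elliptic curves. Choose sections $s_0,s_1$ of a very ample line bundle $L$ whose common zero set $Z$ has codimension two. Following Jouanolou's device, put
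$$X=\{(z,\xi_0,\xi_1)\in L^{-1}\oplus L^{-1}:\ \xi_0s_0(z)+\xi_1s_1(z)=1\}.$$
Contracting the zero section of $L^{-1}\oplus L^{-1}$ gives a Stein space. Since $X$ is closed and avoids the zero section, it is Stein. It is an affine line bundle over $A\setminus Z$, so $\pi_1(X)=\mathbb Z^{2k}$.

The projection of $Z$ along the $i$-th factor of $A$ is a proper subvariety. Hence there is a non-zero theta function $h_i$ on $\mathbb C^k$, independent of $z_i$, which vanishes on the preimage $\tilde Z$ of $Z$. The shears $z\mapsto z+t\,h_i(z)e_i$ preserve $\mathbb C^k\setminus\tilde Z$.

Apply these $k$ shears in succession to a point where no $h_i$ vanishes. This gives a holomorphic map $\mathbb C^k\to A\setminus Z$ which is locally biholomorphic at $0$. Countably many such maps cover $A\setminus Z$ up to a null set. Affine line bundles over $\mathbb C^k$ are trivial, so the pull-backs of $X$ provide the required maps $\mathbb C^{k+1}\to X$.

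For $n=3$ the set $Z$ is finite. The complement of a finite set in a two-dimensional complex torus is Oka, and so is a fibre bundle with Oka base and Oka fibre [5, §5.6]. ∎
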